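\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\im}{Im}

\title[Integer zeros of Krawtchouk polynomials]{Integer zeros of Krawtchouk polynomials and the Radon transform on the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 33C45, 11P21; Secondary 05E30, 44A12}

\begin{document}

\begin{abstract}
We show that the binary Krawtchouk polynomial $K^n_k$ has $O(\log^{10}n)$ integer zeros unless $k=n/2$, and that for each $n$ the table of all values $K^n_k(x)$ has $O(n^{1-1/300})$ zeros off its middle row and column. The first bound comes within a power of $\log n$ of a conjecture of Krasikov and Litsyn. The second settles the generic case of a problem of Diaconis and Graham: the Radon transform over Hamming spheres, or over Hamming balls, is invertible for almost every radius that parity permits. We start from the fact, used by Cohn, Elkies, and Propp in their study of the Aztec diamond, that these polynomials oscillate with a phase whose second derivative is algebraic. We refine the phase until the error is extremely small, continue its second derivative analytically to infinity, and count lattice points near its graph.
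\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main theorems.}

Many questions about the Hamming cube come down to whether a Krawtchouk polynomial vanishes at an integer. One expects this to happen rarely, since the values are large and oscillate without obvious pattern. The purpose of this article is to prove that it is rare, uniformly in the degree.

For integers $0\le k,x\le n$, let $K_k(x)=K_k^n(x)$ be the coefficient of $z^k$ in $(1-z)^x(1+z)^{n-x}$. This is a polynomial of degree $k$ in $x$, with all its roots in $[0,n]$. We call the pair $(k,x)$ a {\sl zero} if $K_k(x)=0$. When $n$ is even, $(k,n/2)$ is a zero exactly when $k$ is odd, and $(n/2,x)$ is a zero exactly when $x$ is odd. Zeros with $k\ne n/2$ and $x\ne n/2$ are called {\sl nontrivial}.

Diaconis and Graham \cite{DG} studied when a function on $\Z_2^n$ can be recovered from its sums over all Hamming spheres, or all Hamming balls, of a given radius. They reduced the question to the existence of integer zeros. The same zeros occur in Lloyd's theorem on perfect codes \cite{MS} and in Stanley's work on switching reconstruction of graphs \cite{St}.

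Most work on the problem has been arithmetic. Chihara and Stanton \cite{CS} and Habsieger and Stanton \cite{HS} found infinite families of nontrivial zeros, and Stroeker and de Weger \cite{SW} treated certain small degrees by solving Diophantine equations. Krasikov and Litsyn \cite{KL} gave nonexistence criteria and upper bounds, and conjectured that for $k\ne n/2$ the number of integer zeros of $K_k$ is bounded by an absolute constant. The general bounds that we know of in the literature have order $\min(k,n-2k)$ for $k<n/2$, which for typical $k$ is linear in $n$. We prove the following.

\begin{thm}\label{column}
If $n\ge2$, $0\le k\le n$, and $k\ne n/2$, then $K^n_k$ has $O(\log^{10}n)$ integer zeros. The implied constant is absolute.
\end{thm}

\begin{thm}\label{table}
For each $n$, the number of nontrivial zeros $(k,x)$ is $O(n^{1-1/300})$.
\end{thm}

Thus, for every large $n$, almost none of the polynomials $K^n_k$ has a nontrivial zero. This answers the question of Diaconis and Graham for all but a vanishing proportion of radii (Corollary~\ref{radon}).

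The idea comes from the work of Cohn, Elkies, and Propp on random domino tilings \cite{CEP}. They wrote a Krawtchouk value, inside the arctic circle, as an amplitude times the cosine of a phase. They showed that the second derivative of this phase is algebraic, and used that fact to control the phase modulo $\pi$ at integer points \cite[Proposition~4 and Lemmas~6, 7, 14, and~15]{CEP}. They needed the oscillation to average out, and did not consider zeros. We use the same structure to show that the phase can seldom hit a prescribed value.

Our other main tool is the determinant method of Bombieri and Pila \cite{BP}. As in the work of Pila \cite{Pi} and Masser \cite{Ma}, we use auxiliary polynomials of logarithmic degree together with a zero estimate. The closest precedent known to us is due to Mangoubi and Weller Kadets \cite{MW}. They combined classical asymptotics with the Bombieri--Pila method to obtain a subpolynomial bound for the number of Legendre polynomials vanishing at a fixed nonzero point.

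Section~\ref{sec-phase} constructs the refined phase. In Section~\ref{sec-lattice} we count lattice points near its graph, assuming a lower bound that is proved in Section~\ref{sec-wronskian}. Section~\ref{sec-conclusion} finishes the proof of Theorem~\ref{column}. Section~\ref{sec-consequences} lets $k$ vary, proves Theorem~\ref{table}, and gives the applications. Section~\ref{sec-speculations} lists some open questions.

\subsection{Features of the results.}

Nontrivial zeros exist for infinitely many $n$. For instance, $2K_2(x)=(n-2x)^2-n$ has integer roots whenever $n$ is a square. They also occur in large degree: the coefficient of $z^{2h}$ in $(1-z^2)^{4h-1}(1+z)^3$ vanishes, so $K^{8h+1}_{2h}(4h-1)=0$.

Summing Theorem~\ref{column} over $k$ gives only $O(n\log^{10}n)$, which would allow every $K_k$ to have a nontrivial zero. The point of Theorem~\ref{table} is that its exponent is less than $1$. We have not optimized the exponent in either theorem.

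We do not prove the absolute bound conjectured by Krasikov and Litsyn, and we do not determine the exceptional radii in the problem of Diaconis and Graham.

\subsection{Preparation for the proof.}

Throughout, $n$ is large. The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Implied constants are absolute unless we say otherwise. We write $B(\xi,r)$ for an open disk in $\C$.

The standard identities \cite[Chapter~5]{MS}
\begin{equation}\label{symm}
\binom nx K_k(x)=\binom nk K_x(k),\qquad K_{n-x}(k)=(-1)^kK_x(k)
\end{equation}
show that the set of zeros has all the symmetries of the square $[0,n]^2$. It is therefore enough to study
$$
\cZ=\{(k,x): K_k(x)=0,\ 0\le k<n/2,\ 0\le x<n/2\}.
$$

Let $G_k=(1-z)^k(1+z)^{n-k}$, and let $v_k(x)$ be the $x$th derivative of $G_k$ at $0$. Thus $v_k(x)=x!\,K_x(k)$, which for $x\le n$ vanishes exactly at the zeros. Comparing coefficients in $(1-z^2)G_k'=(n-2k-nz)G_k$ and $(1-z)G_k'=(n-k)G_{k+1}-kG_k$ gives
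\begin{align}
v_k(x+1)&=(n-2k)v_k(x)-x(n+1-x)v_k(x-1),\label{rec}\\
(n-k)v_{k+1}(x)&=v_k(x+1)+(k-x)v_k(x).\label{mixed}
\end{align}
Since $v_k(0)=1$, running \eqref{rec} backwards shows that $v_k(x)$ and $v_k(x+1)$ cannot both vanish when $0\le x<n$.

We use the centered coordinates
$$
N=\frac{n+1}2,\qquad \mu=\frac n2-k,\qquad \xi=x-N
$$
interchangeably with $(k,x)$, and we put
$$
b=N^2-\xi^2=x(n+1-x),\qquad \Delta=N^2-\mu^2-\xi^2.
$$
The circle $\Delta=0$ corresponds to the arctic circle of \cite{CEP}.

We quote three classical results.

\begin{thm}\label{tools}
\textup{(a) (Two constants theorem \cite[Section~4.3]{Ra}.)} Let $F$ be holomorphic, with $|F|\le A$, on a domain in the Riemann sphere bounded by finitely many arcs. Suppose $\limsup|F|\le a\le A$ at each point of a closed part $\Gamma$ of the boundary. If Brownian motion from $z$ leaves the domain through $\Gamma$ with probability at least $\omega$, then $|F(z)|\le a^\omega A^{1-\omega}$.

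\textup{(b) (Jarn\'\i k \cite{Ja}.)} A strictly convex arc contains $O(n^{2/3})$ lattice points of $[0,n]^2$.

\textup{(c) (Milnor \cite[Theorem~3]{Mi}.)} A subset of the plane defined by a system of weak polynomial inequalities, whose degrees sum to $e$, has $O(e^2)$ connected components.
\end{thm}

\subsection{Outline of the Proof of Theorem~\ref{column}}

If we freeze the coefficients of \eqref{rec}, its characteristic roots are $\mu\pm i\sqrt\Delta$. Apart from a shift of $n$ by $1$, these are $x$ times the reciprocals of the two saddle points in \cite{CEP}. So inside the circle $v_k(x)$ should oscillate, with a phase whose $\xi$-derivative is
$$
\theta=\arg(\mu+i\sqrt\Delta),\qquad\text{where}\qquad
\frac{\partial\theta}{\partial\xi}=-\frac{\mu\xi}{b\sqrt\Delta}.
$$
We improve this approximation $T$ times, with $T$ a power of $\log n$. The result is a function $\Psi$ that is within $O(ne^{-T})$ of an integer at all but $O(T)$ of the zeros with $x<n/2$.

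These zeros give lattice points very near the graph of $\Psi$. The determinant method places them on $O(\log n)$ algebraic curves of degree $O(\log n)$. It remains to show that the graph cannot follow such a curve closely. This is hard to see locally, because near the circle the phase behaves like a $3/2$ power, which is algebraic.

The algebraic second derivative solves the problem. The function $\Psi''$, like $\partial\theta/\partial\xi$, is single-valued up to sign outside four disks in the complex plane. The Wronskian that measures how nearly $\Psi$ satisfies an algebraic equation depends only on $\Psi''$, so its square is single-valued. At infinity $\Psi''$ is asymptotic to a multiple of $\mu\xi^{-2}$, and the Wronskian becomes that of the logarithm. This is nonzero provided $\mu\ne0$, that is, $k\ne n/2$. The two constants theorem carries the lower bound back to the real axis, with a loss independent of $T$.

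\section{Phase Estimates}
\label{sec-phase}

For the moment let $\mu$ be any complex number, and regard $\xi$ as a complex variable. Put
$$
g=\sqrt{-\Delta},\qquad t_\pm=\mu\pm g,
$$
so that $t_+t_-=b$. Let $S=\{\pm N,\pm\sqrt{N^2-\mu^2}\}$ be the set of roots of $b\Delta$, and define
$$
\rho(\xi)=\operatorname{dist}(\xi,S),\qquad
\gamma(\xi)=\frac{|g|}{|\mu|+|g|},\qquad
\Lambda(\xi)=\rho(\xi)\gamma(\xi).
$$
For real points inside the circle, $\Lambda$ is roughly the number of oscillations between $\xi$ and the circle.

The ratio $v_k(x+1)/v_k(x)$ satisfies $\tau(\xi)+b(\xi)/\tau(\xi-1)=2\mu$. We first construct two slowly varying approximate solutions of this equation. Iterating on shrinking disks to get an exponentially small error is a device familiar from Neishtadt's work on averaging \cite{Ne}.

\begin{lem}\label{riccati}
There is an absolute constant $C_0$ with the following property. Let $T\ge1$ be an integer, suppose $\Lambda(\xi_0)\ge C_0T$, write $\rho=\rho(\xi_0)$, and fix a branch of $g$ on $B(\xi_0,\rho)$. Then there are holomorphic functions $\tau_\pm=t_\pm(1+O(1/\rho))$ on $B(\xi_0,\rho/4)$ such that
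\begin{equation}\label{residual}
\tau_\pm(\xi_0)+\frac{b(\xi_0)}{\tau_\pm(\xi_0-1)}-2\mu=O\bigl(e^{-T}|g(\xi_0)|\bigr).
\end{equation}
Each $\tau_\pm(\xi)$ is a rational function of $\mu,g(\xi),\dots,g(\xi-T)$ that does not depend on $\xi_0$. Changing the sign of $g$ interchanges $\tau_+$ and $\tau_-$.
\end{lem}

\begin{proof}
At every point outside $S$ we have $|g'/g|\le1/\rho(\xi)$ and $|b'/b|\le2/\rho(\xi)$. We claim that
\begin{equation}\label{logder}
|t_\pm'/t_\pm|\le12\,\gamma(\xi)/\rho(\xi).
\end{equation}
The larger of $t_\pm$ has modulus at least $(|\mu|+|g|)/2$, and $t_\pm'=\pm g'$, so its logarithmic derivative is at most $2\gamma(\xi)/\rho(\xi)$ in modulus. If $\gamma(\xi)\le1/3$, the smaller has modulus at least $(|\mu|+|g|)/3$ and the same argument applies. If $\gamma(\xi)>1/3$, the relation $t_+t_-=b$ bounds its logarithmic derivative by $4/\rho(\xi)$. This proves \eqref{logder}.

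Write $\gamma=\gamma(\xi_0)$. On $B(\xi_0,\rho/2)$ the functions $\rho(\xi)$, $|g|$, and $\gamma(\xi)$ vary by bounded factors. Let $t$ be one of $t_\pm$ and $\tilde t$ the other. For a function $u$ write $u^*(\xi)=u(\xi-1)$, and set
$$
\lambda=\frac{\tilde t}{t-\tilde t}=O(1/\gamma),\qquad
q=\frac t{t^*}=1+O(\gamma/\rho).
$$
Define
$$
\cT u=-\lambda\left(\frac{q-1}{1+u^*}+(u-u^*)+\frac{(u^*)^2}{1+u^*}\right).
$$
For $\tau=t(1+u)$, direct substitution gives
\begin{equation}\label{fixed}
\tau+b/\tau^*-2\mu=(t-\tilde t)(u-\cT u).
\end{equation}

For $0\le l\le T+1$, let $B_l$ be the disk about $\xi_0$ of radius $\rho/2-l\rho/(4T+4)$. Since $\rho\ge C_0T$, consecutive radii differ by at least $2$. Put $u_0=0$ and $u_{l+1}=\cT u_l$. Then $|u_1|\le A/(2\rho)$ on $B_1$, for an absolute constant $A$.

Suppose $u$ and $\hat u$ are holomorphic and bounded by $A/\rho$ on $B_l$. Applying Cauchy's estimate to the middle term of $\cT$, we get
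$$
\sup_{B_{l+1}}|\cT u-\cT\hat u|
\le \frac C\gamma\cdot\frac{\gamma+T+A}{\rho}\,\sup_{B_l}|u-\hat u|
\le\frac13\sup_{B_l}|u-\hat u|
$$
when $C_0$ is large. By induction, $|u_l|\le A/\rho$ on $B_l$ and $|u_{l+1}-u_l|\le3^{-l}A/(2\rho)$ on $B_{l+1}$. Take $\tau=t(1+u_T)$. Then \eqref{residual} follows from \eqref{fixed}, and the other assertions follow from the construction.
\end{proof}

In the setting of the lemma, choose a branch of $\theta=\frac1{2i}\log(t_+/t_-)$, and let
$$
\vartheta=\frac1{2i}\log\frac{\tau_+}{\tau_-}=\theta+O(1/\rho).
$$
This will be the amount by which the phase advances from $\xi$ to $\xi+1$. To convert a difference into a derivative we use a classical kernel from the calculus of finite differences \cite{No}. On $B(\xi_0,\rho/5)$ define
$$
\psi(\xi)=\frac1{2\tanh\pi T}\int_{-T}^{T}\frac{\vartheta(\xi-\frac12+is)}{\cosh^2\pi s}\,ds.
$$
The normalization makes $\pi\psi$ a weighted average of values of $\vartheta$. A change in the branch of the logarithm adds an integer to $\psi$, and a change in the sign of $g$ negates $\psi$ modulo integers. Hence {\sl $\psi'$ is well defined up to sign}.

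\begin{lem}\label{psi}
In the setting of Lemma~\ref{riccati}, the following hold.

\textup{(a)} $\pi\psi=\theta+O(1/\rho)$ on $B(\xi_0,\rho/5)$.

\textup{(b)} $\pi\int_{\xi_0}^{\xi_0+1}\psi=\vartheta(\xi_0)+O\bigl(e^{-T}(1+|\theta(\xi_0)|)\bigr)$.

\textup{(c)} If $\mu$ is real and $|\mu|<N$, then $\psi'=O(n/\rho^2)$ on $B(\xi_0,\rho/6)$.

\textup{(d)} Near infinity, $\pi\psi'$ has a convergent expansion $\pm i\mu\xi^{-2}+\sum_{l\ge3}a_l\xi^{-l}$.
\end{lem}

\begin{proof}
By \eqref{logder}, $\theta'=O(1/\rho)$ on $B(\xi_0,\rho/2)$. Since the kernel has bounded first moment, (a) follows.

For (b), let $\Theta$ be the primitive of $\vartheta$ that vanishes at $\xi_0$. Integrate $\pi^2\Theta(\xi_0+z)/\sin^2\pi z$ around the rectangle with corners $\pm\frac12\pm iT$. The only residue is $\vartheta(\xi_0)$. The vertical sides contribute $2\pi i\tanh(\pi T)\cdot\pi\int_{\xi_0}^{\xi_0+1}\psi$, and the horizontal sides contribute $O(Te^{-2\pi T}(1+|\theta(\xi_0)|))$.

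For (c), part (a) and Cauchy's estimate give $\pi\psi'=\theta'+O(\rho^{-2})$. If $\rho\le10N$, the bound $\theta'=O(1/\rho)$ suffices. Otherwise $|\xi|$, $|g|$, and $|b|^{1/2}$ are all comparable to $\rho$, and we use the formula $\theta'=\mu\xi/(igb)$.

For (d), take the branch with $g\sim\xi$, so that $\theta'\sim i\mu\xi^{-2}$. In this paragraph implied constants may depend on all parameters. For either choice of $t$, the functions $\lambda$ and $q$ are holomorphic at infinity, with $\lambda=-\frac12+O(\xi^{-1})$ and $q=1+\xi^{-1}+O(\xi^{-2})$. By induction, $u_l$ is holomorphic at infinity and equals $\frac12\xi^{-1}+O(\xi^{-2})$ for all $l\ge1$. The leading terms cancel in $\tau_+/\tau_-$, so $\vartheta-\theta=O(\xi^{-2})$. Differentiating and averaging gives (d).
\end{proof}

Call a real point $(\mu,\xi)$ {\sl deep} if $\Delta>0$ and $\Lambda\ge100C_0T$. For fixed real $\mu$, both $\rho=\sqrt{N^2-\mu^2}-|\xi|$ and $\gamma$ are nonincreasing in $|\xi|$ inside the circle. So the deep values of $\xi$ form an interval symmetric about $0$.

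At deep points we take $g=i\sqrt\Delta$. Because $|t_\pm|/\rho\le|g|/\Lambda$, we have
\begin{equation}\label{close}
\tau_\pm=\mu\pm g+O(|g|/\Lambda).
\end{equation}
Enlarging $C_0$ if necessary, we get $\im\tau_+\ge|g|/2$. Also $\tau_-=\overline{\tau_+}$. We choose the branch $\vartheta=\arg\tau_+\in(0,\pi)$, which makes $\psi$ real at deep points.

Symmetry fixes the constant of integration. Let $x_c=\lfloor n/2\rfloor$ and $\xi_c=x_c-N$. If $n$ is even and $k$ is odd, then $v_k(x_c)=0$, and we put $\chi=0$. In the other cases \eqref{symm} and \eqref{rec} give $v_k(x_c+1)=y\,v_k(x_c)$, where $y=\mu$ if $n$ is even and $y=(-1)^kN$ if $n$ is odd. We then put
$$
\chi=\frac1{2i}\Bigl(\log\bigl(y-\tau_-(\xi_c)\bigr)-\log\bigl(y-\tau_+(\xi_c)\bigr)\Bigr),
$$
with principal logarithms. When $\xi_c$ is deep, the {\sl refined phase} is
\begin{equation}\label{Psi}
\Psi(\xi)=\frac\chi\pi+\int_{\xi_c}^{\xi}\psi.
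\end{equation}
By Lemma~\ref{psi}(a) and \eqref{logder}, it is holomorphic and $O(n)$ on $B(\xi_0,\rho(\xi_0)/5)$ for every deep $\xi_0$.

\begin{prop}\label{phase}
If $(k,x)\in\cZ$ is deep, then $\Psi(\xi)$ is within $O(ne^{-T})$ of an integer.
\end{prop}

\begin{proof}
All points between $\xi$ and $\xi_c$ are deep. For integers $x'$ with $x\le x'\le x_c$, write $\xi'=x'-N$ and
$$
w(x')=v_k(x'+1)-\tau_-(\xi')v_k(x').
$$
Then $\im w(x')=v_k(x')\im\tau_+(\xi')$. It follows that $w(x')\ne0$, that $w(x)$ is real, and that $|v_k(x')|\le2|w(x')|/|g(\xi')|$.

Let $\varepsilon$ be the left side of \eqref{residual} for $\tau_-$ at $\xi'$. For $x'>x$, the recurrence \eqref{rec} gives
$$
w(x')=\frac{b(\xi')}{\tau_-(\xi'-1)}\,w(x'-1)-\varepsilon v_k(x').
$$
The last term is $O(e^{-T}|w(x')|)$, and $b(\xi')>0$. Hence, modulo $2\pi$,
$$
\arg w(x')=\arg w(x'-1)+\vartheta(\xi'-1)+O(e^{-T}).
$$
Moreover $\arg w(x_c)\equiv\chi\pmod\pi$. Summing and using Lemma~\ref{psi}(b), we find that $\arg w(x)\equiv\pi\Psi(\xi)+O(ne^{-T})\pmod\pi$.
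\end{proof}

The zeros that are not deep are handled by linear algebra. Let $J_x$ be the symmetric tridiagonal matrix with rows $0,\dots,x-1$, zero diagonal, and entry $\sqrt{l(n+1-l)}$ in position $(l-1,l)$. By \eqref{rec}, $v_k(x)=\det(2\mu I-J_x)$. We say that $(k,x)\in\cZ$ has {\sl rank} $j$ if $2\mu$ is the $j$th largest eigenvalue of $J_x$.

\begin{lem}\label{rank}
Every point of $\cZ$ has $\Delta>0$ and rank $O(1+\Lambda)$. Among the points of $\cZ$ of a given rank, $k$ is a strictly decreasing function of $x$.
\end{lem}

\begin{proof}
The second assertion is the strict interlacing of the eigenvalues of $J_x$ and $J_{x+1}$.

For the first, recall that a symmetric tridiagonal matrix of size less than $h$, with zero diagonal and entries in $[0,a]$, has largest eigenvalue at most $2a\cos(\pi/h)$. Since $x<n/2$, the entries of $J_x$ increase along the diagonal and are at most $\sqrt b$. Thus $2\mu<2\sqrt b$, which says that $\Delta>0$.

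Let $\theta\in(0,\pi/2)$ satisfy $\mu=\sqrt b\cos\theta$. Then $\theta=\arctan(|g|/\mu)=O(\gamma)$. Put $h=\lceil\pi/\theta\rceil-1$, so that $\pi/(2\theta)\le h<\pi/\theta$. Let $l_0$ be the largest integer $l\le x$ with $l(n+1-l)\le\mu^2$, and note that $x-l_0\le\rho+1$.

Delete from $J_x$ the rows and columns $l_0,l_0+h,l_0+2h,\dots$. The first remaining block has entries at most $\mu$, and the others have size less than $h$. So all eigenvalues of the remaining matrix are less than $2\mu$. By Cauchy's interlacing theorem, the rank is at most the number of deleted rows. That number is at most $1+(\rho+1)/h=O(1+\Lambda)$.
\end{proof}

\section{Lattice Point Estimates}
\label{sec-lattice}

The next lemma is a version of the determinant method of \cite{BP}. The case $r=2$ will be needed in Section~\ref{sec-consequences}. We write $\|P\|$ for the largest modulus of a coefficient of a polynomial $P$.

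\begin{lem}\label{det}
There is an absolute constant $C_1\ge1$ with the following property. Let $r\in\{1,2\}$ and let $d\ge C_1\log^r n$ be an integer. Let $\Psi$ be holomorphic, with $|\Psi|\le n^2$, on a polydisk in $\C^r$ of radius $R\le n$ centered in $[-2n,2n]^r$. Let $X$ be a set of lattice points in the concentric polydisk of radius $R/3$, and suppose each $p\in X$ has an integer $j_p$ with $|\Psi(p)-j_p|\le\exp(-d^{r+3})$.

Then there is a nonzero polynomial $P$ with integer coefficients and total degree less than $d$ such that $P(p,j_p)=0$ for all $p\in X$ and $\|P\|\le\exp(Cd^{r+2}\log n)$.
\end{lem}

\begin{proof}
Let $D$ be the number of monomials of degree less than $d$ in $r+1$ variables; it is comparable to $d^{r+1}$. Form the integer matrix of their values at the points $(p,j_p)$. Its minors are bounded by $A=\exp(Cd^{r+2}\log n)$. It is enough to show that every $D\times D$ minor vanishes, since Cramer's rule then gives a kernel vector whose entries are minors, up to sign, or zero.

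Let $p_0$ be the center, and fix $p_1,\dots,p_D\in X$. Let $f_1,\dots,f_D$ be the monomials evaluated at $(p,\Psi(p))$, viewed as functions of $p$. The function
$$
H(s)=\det\bigl(f_i(p_0+s(p_l-p_0))\bigr)_{i,l}
$$
is holomorphic and bounded by $A$ for $|s|\le2$.

Expand each $f_i$ in its Taylor series about $p_0$. A term of the resulting expansion of $H$ vanishes unless it uses $D$ distinct monomials in $r$ variables. The degrees of such monomials sum to at least $cD^{1+1/r}\ge cd^{r+2+1/r}$. Schwarz's lemma therefore gives
$$
|H(1)|\le A\exp(-cd^{r+2+1/r})<1/2
$$
when $C_1$ is large. Replacing each $\Psi(p_l)$ by $j_{p_l}$ changes the determinant by at most $\exp(Cd^{r+2}\log n-d^{r+3})<1/2$. The minor is an integer, so it is zero.
\end{proof}

We also need to know that the refined phase is far from algebraic. The proof of the following statement occupies the next section. It is essential that its constant does not depend on $T$.

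\begin{prop}\label{lower}
Let $(\mu,\xi_0)$ be deep, with $|\mu|\ge\frac12$, and let $\Psi$ be any primitive of $\psi$ with $|\Psi|\le n^2$ on $B(\xi_0,3)$. Let $d\ge\log n$ be an integer. Then every polynomial $P$ in two variables of total degree less than $d$ satisfies
$$
\max_{\xi_0-1/2\le\xi\le\xi_0+1/2}\bigl|P(\xi+N,\Psi(\xi))\bigr|\ge\|P\|\exp(-Cd^5\log^4n).
$$
\end{prop}

Granting this, we can count the zeros in one interval.

\begin{prop}\label{interval}
There is an absolute constant $C_2$ such that the following holds with $M=\lceil C_2\log^9n\rceil$ and $T=\lceil3M\log n\rceil$. If $k<n/2$ and $(\mu,\xi_0)$ is deep, then fewer than $M$ deep points $(k,x)\in\cZ$ satisfy $|\xi-\xi_0|\le\rho(\xi_0)/100$.
\end{prop}

\begin{proof}
Write $\rho=\rho(\xi_0)$, and suppose there are $M$ such points, with coordinates $\xi_1,\dots,\xi_M$. Take $d=\lceil C_1\log n\rceil$. By Proposition~\ref{phase}, Lemma~\ref{det} applies in the variable $x$, with $r=1$ and $R=\rho/5$. Rescale the resulting polynomial so that $\|P\|=1$, and put $f(\xi)=P(\xi+N,\Psi(\xi))$. Then $|f|\le n^{Cd}$ on $B(\xi_0,\rho/5)$, and $|f(\xi_l)|\le n^{Cd}e^{-T}$ for each $l$.

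For $|\xi-\xi_0|\le1/2$, Hermite's interpolation formula reads
$$
f(\xi)=\sum_{l}f(\xi_l)\prod_{j\ne l}\frac{\xi-\xi_j}{\xi_l-\xi_j}
+\frac1{2\pi i}\oint_{|s-\xi_0|=\rho/10}\frac{f(s)}{s-\xi}\prod_l\frac{\xi-\xi_l}{s-\xi_l}\,ds.
$$
The differences $\xi_l-\xi_j$ are nonzero integers, and each factor in the last product has modulus at most $2/9$. Hence
$$
|f(\xi)|\le n^{Cd}\bigl(Mn^Me^{-T}+e^{-M}\bigr)\le2n^{Cd}e^{-M}.
$$
Proposition~\ref{lower} says that $|f|\ge\exp(-C\log^9n)$ somewhere on this interval. For large $C_2$ this is a contradiction.
\end{proof}

\section{Wronskians}
\label{sec-wronskian}

We now prove Proposition~\ref{lower}, keeping its notation. The set $S$ consists of four real points, at distances between $100C_0$ and $2N$ from $\xi_0$. Let
$$
\Omega=\{\xi\in\C:|\xi-\sigma|>|\xi_0-\sigma|/10\text{ for all }\sigma\in S\}.
$$
On $\Omega$, each of $\rho$, $|g|$, and $\gamma$ is at least one tenth of its value at $\xi_0$. Also $|\xi-\xi_0|\le11|\xi-\sigma|$ for each $\sigma\in S$. Thus
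\begin{equation}\label{omega}
\Lambda(\xi)\ge C_0T\quad\text{and}\quad|\xi-\xi_0|\le11\rho(\xi)\qquad(\xi\in\Omega).
\end{equation}
In particular, $\psi'$ is defined up to sign throughout $\Omega$.

\begin{lem}\label{brown}
Brownian motion on the Riemann sphere, started at infinity, reaches the circle $|\xi-\xi_0|=1$ before leaving $\Omega\cup\{\infty\}$ with probability at least $c/\log^4n$.
\end{lem}

\begin{proof}
For each $\sigma\in S$ consider the annulus
$$
|\sigma-\xi_0|/4\le|\xi-\xi_0|\le4|\sigma-\xi_0|.
$$
The union of these annuli has at most four components, which we call bands. The ratio of the outer to the inner radius of a band is bounded. The motion reaches the outermost band with probability $1$.

From a point on the outer circle of a band, consider the path that follows that circle to the vertical ray above $\xi_0$ and then descends the ray past the inner circle. The removed disks are centered on the real axis. So both the length of this path and its distance from those disks are comparable to the radius of the band. The motion therefore crosses the band within $\Omega$ with probability at least $c$.

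Suppose next that the motion is on the inner circle of a band, of radius $r$. Since $\log|\xi-\xi_0|$ is harmonic, it reaches the next band, or the unit circle if no band remains, before reaching radius $2r$ with probability at least $\log2/\log(2r)\ge c/\log n$. It stays in $\Omega$ while doing so. There are at most four steps of each kind, and the strong Markov property completes the proof.
\end{proof}

Let $D=d(d+1)/2$. For a power series $E(h)$, let $\cW[E]$ be the determinant of the $D\times D$ matrix whose entries are the coefficients of $h^a$ in $h^iE(h)^j$. The rows are indexed by $0\le a<D$, and the columns by the pairs $i,j\ge0$ with $i+j<d$. Rescaling rows and columns gives
\begin{equation}\label{scale}
\cW[E(sh)]=s^{\nu}\cW[E],\qquad \cW[sE]=s^{\nu'}\cW[E],
\end{equation}
where $\nu=\sum a-\sum i\ge0$ and $0\le\nu'=\sum j\le dD$. For $\xi\in\Omega$ put
$$
E_\xi(h)=\sum_{a\ge2}\psi^{(a-1)}(\xi)\frac{h^a}{a!}.
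$$
Near $\xi_0$ this equals $\Psi(\xi+h)-\Psi(\xi)-\psi(\xi)h$.

\begin{lem}\label{wronskian}
There is a point $\xi$ with $|\xi-\xi_0|=1$ and $|\cW[E_\xi]|\ge\exp(-Cd^5\log^4n)$.
\end{lem}

\begin{proof}
The series $E_\xi$ is defined up to sign. By \eqref{scale}, the function
$$
F(\xi)=\cW\bigl[E_\xi((\xi-\xi_0)h)\bigr]^2
$$
is therefore single-valued and holomorphic on $\Omega$.

By Lemma~\ref{psi}(c), $E_\xi(h)=O(n)$ for $|h|<\rho(\xi)/6$. Cauchy's estimate and \eqref{omega} then bound every entry of the matrix defining $F$ by $C^D(Cn)^d$. Since $d\ge\log n$, we get $|F|\le\exp(Cd^5)$ on $\Omega$. In particular, $F$ extends holomorphically to infinity.

By Lemma~\ref{psi}(d), as $\xi\to\infty$ the series $E_\xi((\xi-\xi_0)h)$ tends coefficientwise to $\pm(i\mu/\pi)L(h)$, where $L(h)=h-\log(1+h)$.

We claim that $\cW[L]\ne0$. Substitute $1+h=e^s$. The functions $h^lL^j$ with $l+j<d$ then span the same space as the functions $e^{ls}s^j$ with $l+j<d$. This is the solution space of a linear differential equation of order $D$ with constant coefficients. No nonzero element of it vanishes to order $D$ at $0$, which proves the claim.

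All derivatives of $h^lL^j$ at $h=0$ are integers. So $\cW[L]\prod_{a<D}a!$ is a nonzero integer. Since $|\mu|\ge\frac12$, we conclude from \eqref{scale} that
$$
|F(\infty)|^{1/2}\ge(2\pi)^{-dD}D^{-D^2}\ge\exp(-Cd^5).
$$

Now apply Theorem~\ref{tools}(a) to $F$ on the part of $\Omega\cup\{\infty\}$ outside the unit circle about $\xi_0$, with $\omega$ given by Lemma~\ref{brown}. It shows that $|F|\ge\exp(-Cd^5\log^4n)$ somewhere on that circle. There $|F(\xi)|=|\cW[E_\xi]|^2$, by \eqref{scale}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
We may assume $\|P\|=1$. Put $f(\xi)=P(\xi+N,\Psi(\xi))$, and let $\xi$ be the point given by Lemma~\ref{wronskian}. Then $f(\xi+h)=\tilde P(h,E_\xi(h))$, where
$$
\tilde P(X,Y)=P\bigl(\xi+N+X,\ \Psi(\xi)+\psi(\xi)X+Y\bigr).
$$
The inverse of this affine substitution has coefficients $n^{O(1)}$, so $\|\tilde P\|\ge n^{-Cd}$.

The matrix defining $\cW[E_\xi]$ carries the coefficients of $\tilde P$ to the first $D$ Taylor coefficients of $f$ at $\xi$. By Cauchy's estimate on $|h|=1$, its entries are at most $(Cn)^d$, and those Taylor coefficients are at most $\sup_{B(\xi_0,2)}|f|$. Cramer's rule gives
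$$
\sup_{B(\xi_0,2)}|f|\ge\frac{|\cW[E_\xi]|\,\|\tilde P\|}{D!\,(Cn)^{dD}}\ge\exp(-Cd^5\log^4n).
$$

Finally, $|f|\le n^{Cd}$ on $B(\xi_0,3)$. Brownian motion from any point of $B(\xi_0,2)$ hits the segment $[\xi_0-\frac12,\xi_0+\frac12]$ before leaving $B(\xi_0,3)$ with probability at least $c$. A second application of Theorem~\ref{tools}(a) moves the lower bound to that segment.
\end{proof}

\section{Conclusion of the Proof}
\label{sec-conclusion}

By \eqref{symm}, to prove Theorem~\ref{column} it suffices to fix $k<n/2$ and count the $x$ with $(k,x)\in\cZ$. Choose $M$ and $T$ as in Proposition~\ref{interval}.

By Lemma~\ref{rank}, these zeros have distinct ranks, and those that are not deep have rank $O(T)$. So $O(T)$ of them are not deep.

On the interval of deep points, $\rho$ is the distance to the nearer of $\pm\sqrt{N^2-\mu^2}$, and it lies between $1$ and $n$. That interval can therefore be covered by $O(\log n)$ intervals $|\xi-\xi_0|\le\rho(\xi_0)/100$ with deep centers. Each contains fewer than $M$ deep zeros. The total is $O(T+M\log n)=O(\log^{10}n)$, and Theorem~\ref{column} is proved.

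\section{Consequences of the Theorem}
\label{sec-consequences}

We now fix $n$ and let $k$ vary. We will show that the zeros cluster, and that two zeros near each other satisfy an algebraic equation with few solutions in $\cZ$. Throughout this section we take
$$
\eta=\frac1{250},\qquad V=\lceil n^{1/50}\rceil,\qquad
d=\lceil\log^3n\rceil,\qquad T=\lceil\log^{20}n\rceil.
$$
The lines $k\in V\Z$, which we call vertical, and the lines $x\in V\Z$ cut the plane into closed squares. We call these {\sl cells}.

\subsection{The phase in two variables}

The formula for $\chi$ depends on the parity of $k$. Once a parity is chosen, \eqref{Psi} makes sense for non-integral $k$ too, and defines a function $\Psi(\mu,\xi)$. We compare it with the leading phase
$$
\Phi(\mu,\xi)=\int_0^\xi\theta(\mu,s)\,ds.
$$

\begin{lem}\label{two}
There is an absolute constant $c_0>0$ with the following property. Let $(\mu_0,\xi_0)$ be a real point at which $\Delta$ has value $\Delta_0\ge n^{4/3+\eta}$, and put $R=c_0\Delta_0/N$. For either parity, $\Psi$ and $\Phi$ extend holomorphically to the polydisk of radius $R$ about this point. All real points of the polydisk are deep, and on the polydisk
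$$
|\Psi|\le n^2,\qquad \pi\Psi-\Phi=O(\log n+n^2/\Delta_0).
$$
\end{lem}

\begin{proof}
Consider the complex points with $|\mu-\mu_0|<2R$ and with $\xi$ within $2R$ of the segment $[-|\xi_0|,|\xi_0|]$. At such a point $\Delta$ differs by $O(c_0\Delta_0)$ from a real number that is at least $\Delta_0$. For small $c_0$, the function $g=i\sqrt\Delta$ is therefore holomorphic, with
$$
\im g\ge|g|/2\ge\sqrt{\Delta_0}/3,\qquad\text{while}\qquad|\im\mu|\le2c_0\sqrt{\Delta_0}.
$$

The distances from $\xi$ to $\pm\sqrt{N^2-\mu^2}$ are $O(N)$ and have product $|\Delta|$. Also $N-|\xi_0|\ge\Delta_0/(2N)$. Hence $\rho\ge c\Delta_0/N$ and $\gamma\ge c\sqrt{\Delta_0}/N$, so that
$$
\Lambda\ge cn^{3\eta/2}\ge100C_0T.
$$

Lemma~\ref{riccati} now applies at all these points, and its construction is holomorphic in $\mu$ as well as $\xi$. By \eqref{close}, the numbers $\tau_+$ and $y-\tau_-$ have imaginary part at least $1$, the numbers $\tau_-$ and $y-\tau_+$ have imaginary part at most $-1$, and all four are $O(n)$. Principal logarithms thus extend $\theta$, $\vartheta$, and $\chi$ holomorphically, with bound $O(\log n)$. Integrating Lemma~\ref{psi}(a) along a path of length $O(n)$ gives the estimates.
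\end{proof}

\subsection{Lines}

Along a line, the argument is close to that of \cite{CEP}. The second derivative of the phase is algebraic, so the phase is convex or concave on a bounded number of pieces.

\begin{lem}\label{lines}
Every line contains $O(n^{11/12})$ points of $\cZ$.
\end{lem}

\begin{proof}
For lines parallel to an axis this follows from Theorem~\ref{column} and \eqref{symm}. Otherwise we may parametrize the lattice points of the line as $(\mu,\xi)=p+s(a_1,a_2)$ with $s\in\Z$, where $a_1,a_2$ are nonzero coprime integers. We may assume $|a_1|,|a_2|\le n^{1/12}$, since otherwise the line has only $O(n^{11/12})$ lattice points in $[0,n]^2$.

Inside the circle, $\Phi_\xi=\arccos(\mu/\sqrt{N^2-\xi^2})$ and $\Phi_\mu=-\arcsin(\xi/\sqrt{N^2-\mu^2})$. Differentiating again gives
\begin{align*}
\frac{d^2\Phi}{ds^2}
&=-\frac1{\sqrt\Delta}\left(\frac{a_1^2\mu\xi}{N^2-\mu^2}+2a_1a_2+\frac{a_2^2\mu\xi}{N^2-\xi^2}\right)\\
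&=-\frac{H(s)}{\sqrt\Delta\,(N^2-\mu^2)(N^2-\xi^2)},
\end{align*}
where
$$
H=\bigl(N^2(a_1^2+a_2^2)-\beta^2\bigr)\mu\xi+2a_1a_2N^2\Delta,\qquad\beta=a_1\xi-a_2\mu.
$$
The quantity $\beta$ is constant along the line. So $H$ is a quadratic polynomial in $s$. Its leading coefficient is $-a_1a_2(\beta^2+N^2(a_1^2+a_2^2))$, which has modulus at least $N^2$.

There are no points of $\cZ$ with $\Delta\le0$. Discard the values of $s$ with $0<\Delta<n^{11/6}$, and those within $n^{11/12}$ of a complex root of $H$. This removes $O(n^{11/12})$ integers and leaves $O(1)$ intervals. On those intervals $|d^2\Phi/ds^2|\ge cn^{-7/6}$.

At each remaining point, Lemma~\ref{two} applies with $R\ge cn^{5/6}$ and gives $\pi\Psi-\Phi=O(n^{1/6})$. By Cauchy's estimates, the first and second $s$-derivatives of $\pi\Psi-\Phi$ are $O(1)$ and $O(n^{-4/3})$. So on each interval, for either parity, $d\Psi/ds=O(n^{1/12})$, while $d^2\Psi/ds^2$ has constant sign and modulus at least $cn^{-7/6}$.

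Let $s_1<s_2<\cdots$ be the points of $\cZ$ in one interval with $k$ of one parity, and let $j_1,j_2,\dots$ be the integers supplied by Proposition~\ref{phase}. The error $ne^{-T}$ is much smaller than $n^{-7/6}$. Hence the fractions $(j_{l+1}-j_l)/(s_{l+1}-s_l)$ are strictly monotone and $O(n^{1/12})$. At most $O(n^{3/4})$ of them have $s_{l+1}-s_l\le n^{1/3}$, and at most $n^{2/3}$ have $s_{l+1}-s_l>n^{1/3}$.
\end{proof}

\subsection{Close pairs}

\begin{lem}\label{pairs}
One can delete $O(V^3n^{11/12})$ points from $\cZ$ so that no cell contains two of the remaining points.
\end{lem}

\begin{proof}
Put $U(k,x)=n(n-1)\cdots(n-k+1)\,v_k(x)$. It satisfies \eqref{rec}, and \eqref{mixed} becomes $U(k+1,x)=U(k,x+1)+(k-x)U(k,x)$. Define polynomials $\alpha_{i,l}(k,x)$ for $i,l\ge0$ by $\alpha_{0,0}=0$, $\alpha_{0,1}=1$, and
\begin{align*}
\alpha_{0,l+1}&=(n-2k)\alpha_{0,l}-(x+l)(n+1-x-l)\alpha_{0,l-1},\\
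\alpha_{i+1,l}&=\alpha_{i,l+1}+(k+i-x-l)\alpha_{i,l}.
\end{align*}
By induction, $\alpha_{i,l}$ has degree at most $i+l-1$. For $l\ge1$ its coefficient of $k^{i+l-1}$ is $(-1)^i(-2)^{l-1}$, so it is not the zero polynomial.

If $(k,x)$ is a zero with $x<n$, then $U(k,x+1)\ne0$, and for $k+i\le n$ we have
$$
U(k+i,x+l)=\alpha_{i,l}(k,x)\,U(k,x+1).
$$
So if $(k+i,x+l)$ is also a zero, then $\alpha_{i,l}(k,x)=0$.

Any two distinct zeros in a cell can be put in this position, with $0\le i\le V$ and $1\le l\le V$, by a symmetry of the square. Thus there are $O(V^2)$ algebraic curves of degree at most $2V$ whose union contains at least one of any two zeros in the same cell. We delete the points of $\cZ$ on these curves.

Each linear component contributes $O(n^{11/12})$ points, by Lemma~\ref{lines}. Consider an irreducible component of degree $e\ge2$. If it is not real, it has at most $e^2$ real points by B\'ezout's theorem. If it is real, cut it along the $O(e^2)$ vertical lines that are asymptotes or pass through a singular point, a flex, or a point of vertical tangency. This leaves $O(e^3)$ points and $O(e^3)$ strictly convex arcs, so Theorem~\ref{tools}(b) gives $O(e^3n^{2/3})$ lattice points. The total is $O(V^3n^{11/12}+V^5n^{2/3})=O(V^3n^{11/12})$.
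\end{proof}

\subsection{Clustering}

\begin{lem}\label{cluster}
The points of $\cZ$ with $\Delta\ge n^{4/3+\eta}$ are contained in $O(nV^{-1}\log^{21}n)$ cells.
\end{lem}

\begin{proof}
In Lemma~\ref{two}, $R$ is comparable to the distance from the center of the polydisk to the circle. Working in dyadic annuli, we can cover the region $\Delta\ge n^{4/3+\eta}$ by $O(n^{2/3})$ squares centered at points of the region, each with half-side $R/8$ for its own value of $R$, in such a way that $\sum R=O(n\log n)$.

Fix one square and one parity of $k$. Let $Q$ be the rectangle formed by the cells that meet the square. Since $R\ge cn^{1/3}$ is much larger than $V$, the rectangle lies in the polydisk of radius $R/4$. We will show that the points of $\cZ\cap Q$ of this parity lie in $O(T^2+TR/V)$ cells. Summing over squares and parities then proves the lemma.

By Proposition~\ref{phase} and Lemma~\ref{two}, we can apply Lemma~\ref{det} to these points with $r=2$. We obtain a nonzero integer polynomial $P(k,x,j)$ of degree less than $d$. The function $f=P(k,x,\Psi)$ is bounded by $A=\exp(C\log^{13}n)$ on the polydisk of radius $R$, and by $Ae^{-T}$ at each of our points. Its Taylor polynomial $\tilde f$ of degree $T$ about the center is real, and differs from $f$ by at most $Ae^{-T}$ on $Q$. So our points lie in the set
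$$
Y=\{p\in Q:|\tilde f(p)|\le e^{-T/2}\},
$$
and $|f|\le2e^{-T/2}$ on $Y$. Each line meets $Y$ in $O(T)$ intervals, some of which may be points.

Call an integer $k$ exceptional if $k=n/2$ or if $P(k,\cdot,\cdot)$ is the zero polynomial. There are at most $d$ exceptional values. For any other integer $k$ we have $|\mu|\ge\frac12$ and $\|P(k,\cdot,\cdot)\|\ge1$. Proposition~\ref{lower} then shows that every unit segment of that vertical line in $Q$ contains a point where
$$
|f|\ge\exp(-C\log^{19}n)>2e^{-T/2}.
$$
So the line meets $Y$ in $O(T)$ intervals of length less than $1$. There are $O(R/V)$ vertical grid lines through $Q$, each carrying $O(R/V)$ cell edges. It follows that $O((T+d)R/V)$ vertical cell edges meet $Y$.

Now consider a cell of $Q$ that meets $Y$ but whose vertical edges do not. If one of its horizontal edges meets $Y$, that edge contains an entire interval of $Y$ on a horizontal grid line. This happens for $O(TR/V)$ cells. Otherwise the interior of the cell contains a connected component of $Y$, and by Theorem~\ref{tools}(c) this happens for $O(T^2)$ cells.
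\end{proof}

\begin{proof}[Proof of Theorem~\ref{table}]
By \eqref{symm}, the number of nontrivial zeros is $4|\cZ|$. First delete from $\cZ$ the points with $\mu<n^{1-\eta}$ or $|\xi|<n^{1-\eta}$. By Theorem~\ref{column}, there are $O(n^{1-\eta}\log^{10}n)$ of them. Next delete the points given by Lemma~\ref{pairs}. The number of points left is at most the number of cells needed to cover them.

Lemma~\ref{cluster} covers those with $\Delta\ge n^{4/3+\eta}$. At the others, $\rho\le\Delta/|\xi|$ and $\gamma\le\sqrt\Delta/\mu$, so $\Lambda\le n^{7\eta/2}$. By Lemma~\ref{rank}, these points lie on $O(n^{7\eta/2})$ monotone chains, one for each rank. A monotone chain is covered by $O(n/V)$ cells. Altogether,
$$
|\cZ|=O\bigl(n^{1-\eta}\log^{10}n+V^3n^{11/12}+nV^{-1}\log^{21}n+n^{1+7\eta/2}V^{-1}\bigr).
$$
With $\eta=1/250$ and $V=\lceil n^{1/50}\rceil$, every term is $O(n^{1-1/300})$.
\end{proof}

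\subsection{The Radon transform}

The {\sl Radon transform} over a set $A\subseteq\Z_2^n$ sends a function $f:\Z_2^n\to\C$ to the function $y\mapsto\sum_{z\in y+A}f(z)$.

\begin{cor}\label{radon}
If $n$ is even and $k$ is odd, the Radon transform over the Hamming sphere of radius $k$ is not invertible. For each $n$, it is invertible for all but $O(n^{1-1/300})$ of the radii $k\in\{0,\dots,n\}$ not excluded in this way. The same holds for Hamming balls, with ``$n$ is odd'' in place of ``$n$ is even.''
\end{cor}

\begin{proof}
We use the reduction in \cite{DG}. The transform is diagonalized by the characters of $\Z_2^n$. For the sphere, its eigenvalue on a character of weight $x$ is $K_k^n(x)$. For the ball of radius $k<n$, the eigenvalue is $\sum_{l\le k}K^n_l(x)$. This is positive for $x=0$. For $x\ge1$ it equals $K_k^{n-1}(x-1)$, as one sees by dividing the generating function by $1-z$. The ball of radius $n$ never gives an invertible transform. The corollary now follows from Theorem~\ref{table} and the description of the trivial zeros.
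\end{proof}

\section{Speculations}
\label{sec-speculations}

We expect that for each $n$ there are only $n^{o(1)}$ nontrivial zeros. A proof along the present lines would need two further ingredients. One is an analogue of Proposition~\ref{lower} along arbitrary algebraic curves in the $(k,x)$-plane. The other is a replacement for Lemma~\ref{riccati} among the first few zeros next to the circle. The absolute bound of Krasikov and Litsyn seems to require arithmetic information as well, since the determinant method says nothing about a few widely separated lattice points.

Lemma~\ref{riccati} uses little beyond the fact that the recurrence has algebraic characteristic roots, and Section~\ref{sec-wronskian} rests on the logarithmic term in the phase at infinity. It is natural to ask whether Theorem~\ref{column} extends to nonbinary Krawtchouk polynomials and to Hahn and Racah polynomials. The integer zeros of the last two families are the zeros of the $3j$ and $6j$ symbols.

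\end{document}
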